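# Optimal oracle rates for mixed-integer convex optimization, and a counterexample to Oertel's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider convex minimization with $n$ integer and $d$ continuous variables in a box of radius $R$, and let $L$ be the usual logarithmic accuracy parameter. The best known bounds on the number of first-order queries were $\Omega(2^ndL)$ and $O(2^nd(n+d)L)$. We prove the upper bound $O(2^n(dL+\log R+n\log\min\{2n,R\}))$. It matches the lower bound up to a universal constant factor and an additive term that depends only on $n$. The proposed route to closing this gap was Oertel's conjecture on mixed-integer centerpoints. We show that the conjecture is false, and that it holds up to a factor $O(n)$ independent of $d$.

## 1. Introduction

Basu, Conforti, Cornuéjols, Weismantel and Weltge [1] showed that, under natural assumptions, a minimizer of a convex function over a set $S$ can be certified by at most $h(S)$ subgradients. Here $h(S)$ is the Helly number, which equals $2^n(d+1)$ for $\mathbb Z^n\times\mathbb R^d$. Their construction repeatedly minimizes the function itself, so it does not say how many subgradients are needed to *find* a solution. We address that question.

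Throughout, $n\ge1$, $d\ge0$, $N=n+d$ and $\Lambda=\mathbb Z^n\times\mathbb R^d$. All implied constants are universal.

### 1.1 Oracle complexity

We use the standard model of [2, 3]. The problem is
$$\min\{f(x):x\in C\cap\Lambda\},$$
where $f:\mathbb R^N\to\mathbb R$ is convex, $C$ is closed and convex, and:

- $C\subseteq[-R,R]^N$;
- if $(z^*,y^*)$ is optimal, then $C$ contains a cube $\{z^*\}\times(\hat y+[-\rho,\rho]^d)$;
- $f$ is $M$-Lipschitz in the $\ell_\infty$ norm on each integer fiber $\{z\}\times[-R,R]^d$ of the box.

A separation query at $x$ either confirms $x\in C$ or returns $g\ne0$ with $\langle g,p-x\rangle<0$ for all $p\in C$. A subgradient query returns $f(x)$ and a subgradient at $x$. The task is to output a feasible point whose value is within $\varepsilon$ of the optimum, or to report infeasibility. Only queries are counted.

We assume $R\ge2$, $0<\rho\le1$ and $0<\varepsilon\le M$, and put
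$$L=\log\frac{MR}{\rho\varepsilon}\ \ge\ \log R .$$

Without integer variables, the complexity is $\Theta(dL)$, by Nemirovski and Yudin [11]. With integer variables, the best known bounds were as follows.

| | Lower bound | Upper bound |
|---|---|---|
| $d\ge1$ | $\Omega(2^ndL)$ [3] | $O(2^nd(n+d)L)$ [2, 4, 5] |
| $d=0$ | $\Omega(2^n\log R)$ [2] | $O(2^nn\log R)$ [2, 4] |

The upper bounds come from the centerpoint method of Oertel and Basu–Oertel. The mixed-integer lower bound is due to Basu, Jiang, Kerger and Molinaro, who point to the remaining factor of the dimension as an open gap.

**Theorem 1.** *There is a deterministic algorithm that queries only points of $\Lambda$ and solves the problem with*
$$O\Big(2^n\big(dL+\log R+n\log\min\{2n,R\}\big)\Big)$$
*queries. For $d=0$ it returns an exact optimum.*

The bound is always $O(2^n(n+d)L)$. Together with the lower bounds above, it gives the following.

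**Corollary 2.** *The oracle complexity is $\Theta(2^n(dL+\log R))$ whenever $n=O(d)$, and whenever $dL+\log R\ge n\log n$. In particular:*

- *for all $n,d\ge1$ it is $\Theta(2^ndL)$ once $\varepsilon/M\le n^{-n/d}$;*
- *for $d=0$ it is $\Theta(2^n\log R)$ once $R\ge n^n$.*

So for $d\ge1$, the cost per bit of accuracy is the Helly number, up to a universal constant.

### 1.2 Oertel's conjecture

Let $\mu$ be the mixed-integer volume, that is, counting measure on $\mathbb Z^n$ times Lebesgue measure on $\mathbb R^d$. Let $C$ be a convex body with $\mu(C)>0$. The *depth* of a point $x$ is the infimum of $\mu(C\cap H)$ over closed halfspaces $H\ni x$. Define
$$F(n,d)=\inf_C\ \sup_{x\in C\cap\Lambda}\frac{\operatorname{depth}(x)}{\mu(C)}.$$

Oertel [5, Conjecture 4.1.20] conjectured that $F(n,d)\ge2^{-n}(d/(d+1))^d$. The conjecture is also stated in the weaker form $F(n,d)\ge1/(e2^n)$ [7]. It is the route to a better oracle bound proposed in [3].

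The best known general bound was $F(n,d)\ge1/(2^n(d+1))$ [4]. The conjecture had been verified for bodies with a large projection onto $\mathbb R^n$, by Basu–Oertel [4], Cristi–Salas [6] and Cheng–Basu [7]. Cheng and Basu [8] also proved it for three fibers in $\mathbb Z\times\mathbb R^2$.

**Theorem 3.** *Both forms of Oertel's conjecture are false. For all $n\ge2^{20}$ and $d\ge10^8$,*
$$F(n,d)\le\frac{1-10^{-8}}{e\,2^n}.$$

**Theorem 4.** *For all $n,d\ge1$,*
$$F(n,d)\ge\frac1{768\,(n+1)\,2^n}.$$

We have not optimized any constants.

### 1.3 Method

We measure progress by a barrier function in place of the volume. The barrier is a periodic version of the universal barrier of Nesterov and Nemirovski [12]. The algorithm queries a near-minimizer of the barrier over $\Lambda$, in the spirit of Vaidya's method [13] and of the greedy construction in [1].

The analysis uses the parity argument behind the Doignon–Bell–Scarf theorem [9]. Among any $2^n+1$ queries, two have their midpoint in $\Lambda$. That midpoint would have been a better query, unless the minimum of the barrier rose between the two. Parity is used in a related way to cluster near-closest lattice vectors in [15].

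Section 2 proves the bound $O(2^n(dL+n\log R))$, and Section 3 completes the proof of Theorem 1. Sections 4 and 5 prove Theorems 3 and 4 and can be read independently.

## 2. The algorithm

The *parity* of $(z,y)\in\Lambda$ is $z\bmod2$. If $a,b\in\Lambda$ have the same parity, then $(a\pm b)/2\in\Lambda$.

Let $\Gamma=\mathbb Z^n\times\{0\}$. Give $G=\mathbb R^N/\Gamma$ the Lebesgue measure of the fundamental domain $[-\frac12,\frac12)^n\times\mathbb R^d$.

### 2.1 The barrier

A *region* is the intersection of $[-R,R]^N$ with finitely many open halfspaces. For a region $K$ and a point $x\in K$, define
$$s_{K,x}(h)=\sup_{p\in K}\langle h,p-x\rangle,\qquad
\varphi_{K,x}(h)=\sup_{m\in\Gamma}e^{-s_{K,x}(h+m)},\qquad
U(K,x)=\int_G\varphi_{K,x}.$$

The function $s_{K,x}$ is nonnegative, continuous and sublinear. The function $\varphi_{K,x}$ is $\Gamma$-periodic and lower semicontinuous, so $U(K,x)\in(0,\infty]$ is well defined. Subadditivity gives
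$$\varphi_{K,x}(h+g)\ge e^{-s_{K,x}(g)}\,\varphi_{K,x}(h)\qquad(g,h\in\mathbb R^N).\tag{1}$$

**Lemma 5.**

(a) *If $x\in K'\subseteq K$, then $U(K',x)\ge U(K,x)$.*

(b) *$U(K,x)\ge(2R)^{-n}R^{-d}$.*

(c) *If $x+(\{0\}\times[-r,r]^d)\subseteq K$ with $r>0$, then $U(K,x)\le(2/r)^d$.*

*Proof.* Part (a) holds because $s_{K',x}\le s_{K,x}$.

For (b), we have $\varphi_{K,x}(h)\ge e^{-2R\|h\|_1}$. The integral of the right side over the fundamental domain is $((1-e^{-R})/R)^nR^{-d}$.

For (c), write $h=(h',h'')\in\mathbb R^n\times\mathbb R^d$. Then $s_{K,x}(h+m)\ge r\|h''\|_1$ for all $m\in\Gamma$. Hence $\varphi_{K,x}(h)\le e^{-r\|h''\|_1}$, which has integral $(2/r)^d$. ∎

The next lemma is the main step. Its gain does not depend on the dimension.

**Lemma 6 (midpoint lemma).** *Let $K'\subseteq K$ be regions, and let $a\in K\cap\Lambda$ and $b\in K'\cap\Lambda$ have the same parity. Suppose some $g$ satisfies $\langle g,p-a\rangle<0$ for all $p\in K'$. Then*
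$$2\,U\Big(K,\frac{a+b}2\Big)\le U(K,a)+\Big(1-\frac1{125}\Big)U(K',b).$$

*Proof.* We may assume that the right side is finite. Put $c=(a+b)/2$ and $v=(a-b)/2\in\Lambda$. For every $h$,
$$s_{K,a}(h)=s_{K,c}(h)-\langle h,v\rangle,\qquad s_{K',b}(h)\le s_{K,c}(h)+\langle h,v\rangle.$$
Therefore
$$2\cosh(\langle h,v\rangle)\,e^{-s_{K,c}(h)}\le\varphi_{K,a}(h)+\varphi_{K',b}(h).\tag{2}$$

Let $A=\{h:\operatorname{dist}(\langle h,v\rangle,\mathbb Z)\ge\frac14\}$. This set is $\Gamma$-invariant, because $\langle m,v\rangle\in\mathbb Z$ for $m\in\Gamma$. On $A$ we have $\cosh\langle h,v\rangle\ge\cosh\frac14\ge\frac{33}{32}$. Apply (2) at $h+m$, divide by the hyperbolic cosine, and take the supremum over $m\in\Gamma$. This gives
$$2\varphi_{K,c}\le\varphi_{K,a}+\varphi_{K',b}-\tfrac1{33}\mathbf 1_A\,\varphi_{K',b}.\tag{3}$$

Since $b\in K'$, we have $\langle g,v\rangle>0$. Rescale $g$ so that $\langle g,v\rangle=\frac12$. Then $s_{K',b}(g)\le\langle g,a-b\rangle=1$, and translation by $g$ maps $G\setminus A$ into $A$. By (1),
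$$\int_A\varphi_{K',b}\ \ge\ \int_{G\setminus A}\varphi_{K',b}(h+g)\,dh\ \ge\ e^{-1}\int_{G\setminus A}\varphi_{K',b}.$$
Thus $\int_A\varphi_{K',b}\ge U(K',b)/(1+e)$. Now integrate (3) and use $33(1+e)<125$. ∎

### 2.2 The algorithm and its correctness

Set $r=\rho\varepsilon/(2MR)$ and $K_0=[-R,R]^N$. For $t=0,1,2,\dots$, do the following.

1. Let $u_t=\inf\{U(K_t,x):x\in K_t\cap\Lambda\}$, with $\inf\emptyset=\infty$. If $u_t>(2/r)^d$, stop. Output the best feasible point queried so far, or report infeasibility if there is none.
2. Choose $x_t\in K_t\cap\Lambda$ with $U(K_t,x_t)\le1.001\,u_t$, by any fixed rule.
3. Query $x_t$. If $x_t\notin C$, let $g_t$ be the separating vector. Otherwise let $g_t$ be the subgradient. If it is zero, output $x_t$, which is optimal.
4. Set $K_{t+1}=\{p\in K_t:\langle g_t,p-x_t\rangle<0\}$.

Each iteration uses at most two queries.

To prove correctness, suppose that the instance is feasible and that the algorithm stops in step 1 at time $t$. Let $x^*$ be optimal. Shrink the cube of radius $\rho$ in its fiber towards $x^*$ by the factor $\varepsilon/(2MR)$. The result is a cube $Q\subseteq C\cap\Lambda$ of radius $r$, on which $f\le f(x^*)+\varepsilon$.

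Suppose that no queried feasible point has value at most $f(x^*)+\varepsilon$. Separation cuts retain $Q$. So do subgradient cuts, because for $p\in Q$ and feasible $x_i$,
$$\langle g_i,p-x_i\rangle\le f(p)-f(x_i)<0 .$$
Hence $Q\subseteq K_t$. Lemma 5(c) then gives $u_t\le(2/r)^d$, contradicting the stopping rule.

For $d=0$ we have $Q=\{x^*\}$, and the same argument shows that an exact optimum is queried.

### 2.3 Counting iterations

By Lemma 5(a), the sequence $u_t$ is nondecreasing. For a time $t$ at which a cut is made, call $p\in K_t\cap\Lambda$ *$t$-good* if
$$U(K_t,p)\le1.003\,u_t\qquad\text{and}\qquad\langle g_t,p-x_t\rangle\ge0 .$$
The point $x_t$ is always $t$-good. Put $\kappa=1.002$.

**Lemma 7.** *Let $0\le k\le n$ and $0<\alpha\le\beta$. Let $I$ be an interval of times at which cuts are made. Suppose that for each $t\in I$ we have $\alpha\le u_t\le\beta$, and that $t$-good points occur in at least $2^k$ parity classes. Then*
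$$|I|\le2^{n-k}\big(1+\log_\kappa(\beta/\alpha)\big).$$

*Proof.* Take any $2^{n-k}+1$ consecutive times in $I$. There are only $2^n$ parity classes. So among these times there are $i<j$, an $i$-good point $a$ and a $j$-good point $b$, with $a$ and $b$ of the same parity.

Every $p\in K_j$ satisfies $\langle g_i,p\rangle<\langle g_i,x_i\rangle\le\langle g_i,a\rangle$. Hence Lemma 6 applies with $K=K_i$ and $K'=K_j$. Since $(a+b)/2\in K_i\cap\Lambda$, it gives
$$2u_i\le1.003\,(u_i+0.992\,u_j),$$
and so $u_j\ge\kappa u_i$. Thus $u_t$ grows by a factor of at least $\kappa$ every $2^{n-k}$ steps within $I$. ∎

Let $T$ be the total number of cuts. Apply Lemma 7 with $k=0$, $\alpha=(2R)^{-n}R^{-d}$ and $\beta=(2/r)^d$. Since $\log(2R/r)\le4L$, we obtain
$$T=O\big(2^n(dL+n\log R)\big).\tag{4}$$

## 3. Removing the factor $n$ from $n\log R$

We now show that while $u_t$ is very small, good points occur in many parity classes. The same algorithm therefore advances faster during those iterations.

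**Lemma 8.** *For $0<\lambda\le1$, we have $\int_G\varphi_{K,x}^{\lambda}\le\lambda^{-N}U(K,x)$.*

*Proof.* Let $\pi:\mathbb R^N\to G$ be the quotient map. We claim that for every open convex set $P$ and every $\tau\ge1$,
$$|\pi(\tau P)|\le\tau^N|\pi(P)|.\tag{5}$$
By exhaustion we may assume that $P$ is bounded. Each point of $\pi(P)$ has exactly one lexicographically smallest preimage in $P$, and likewise for $\tau P$. With $m$ ranging over the lexicographically positive elements of $\Gamma$, this gives
$$|\pi(P)|=\Big|P\setminus\bigcup_m(P+m)\Big|,\qquad
|\pi(\tau P)|=\tau^N\Big|P\setminus\bigcup_m(P+m/\tau)\Big|.$$
Convexity gives $P\cap(P+m)\subseteq P+m/\tau$, which proves (5).

Now take $P=\{s_{K,x}<1\}$. For $t>0$ we have $\{\varphi_{K,x}>e^{-t}\}=\pi(tP)$. Therefore
$$\int_G\varphi_{K,x}^\lambda=\int_0^\infty e^{-t}\,|\pi(tP/\lambda)|\,dt\le\lambda^{-N}\int_0^\infty e^{-t}\,|\pi(tP)|\,dt=\lambda^{-N}U(K,x).\qquad∎$$

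The next lemma is a transference statement. Its Fourier-analytic proof is in the tradition of Banaszczyk [14]. Put
$$J=2\cdot4^N(2N^2)^d(2000N^4)^n,\qquad\text{so that}\quad\log J=O(N\log2N).$$

**Lemma 9.** *Let $K$ be a region, $x\in K\cap\Lambda$ and $1\le k\le n$. Suppose that*
$$U(K,x)<\frac1{JR^d(2R+1)^{k-1}}.$$
*Then there are $2^k$ vectors $w\in\Lambda$ of distinct parities such that $x\pm w\in K$ and $U(K,x\pm w)\le U(K,x)/0.999$.*

*Proof.* Write $s,\varphi,U$ for $s_{K,x},\varphi_{K,x},U(K,x)$. Let
$$S=(\overline K-x)\cap(x-\overline K)=\{w:|\langle g,w\rangle|\le s(g)\text{ for all }g\}.$$
This is a symmetric convex subset of $[-R,R]^N$. Let $S'$ be its projection onto $\mathbb R^n$.

*Step 1: a random point of $\Lambda$.* Let $\psi=\sqrt{\varphi/U}$. Then $\|\psi\|_2=1$, and Lemma 8 gives $\|\psi\|_1\le2^N\sqrt U$. The dual group of $G$ is $\Lambda$. For $w\in\Lambda$, set
$$\hat\psi(w)=\int_G\psi(h)e^{-2\pi i\langle h,w\rangle}\,dh.$$
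By Plancherel's theorem, $|\hat\psi|^2$ is a probability density with respect to $\mu$. It is bounded by $\|\psi\|_1^2\le4^NU$.

Let $X$ have this density. Plancherel's theorem and (1) give
$$\mathbb E\cos(2\pi\langle g,X\rangle)=\int_G\psi(h+g)\psi(h)\,dh\ge e^{-s(g)/2}\ge1-\frac{s(g)}2.$$
Fix $g$ with $s(g)\le1$. Apply this inequality to $tg$ and average over $t\in[0,1/N]$. With $Y=2\pi\langle g,X\rangle/N$, the result is
$$\mathbb E\Big[1-\frac{\sin Y}{Y}\Big]\le\frac1{4N}.$$
The integrand is nonnegative, and it is at least $\frac12$ when $|Y|\ge2\pi$. Hence
$$\Pr\big(|\langle g,X\rangle|\ge N\big)\le\frac1{2N}.\tag{6}$$

*Step 2: $X\in N^2S$ with probability at least $\frac12$.* For $\ell\ge1$, the set $P_\ell=\{g:s(g)\le1,\ \|g\|_2\le\ell\}$ is a compact neighborhood of $0$. Choose $h_1,\dots,h_N\in P_\ell$ maximizing $|\det(h_1,\dots,h_N)|$. By Cramer's rule, every $g\in P_\ell$ is a linear combination of the $h_i$ with coefficients in $[-1,1]$.

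By (6) and a union bound, with probability at least $\frac12$ we have $|\langle g,X\rangle|\le N^2$ for all $g\in P_\ell$. These events decrease as $\ell\to\infty$, and their intersection is $\{X\in N^2S\}$. The bound on the density now gives
$$\tfrac12\le4^NU\,\mu(N^2S)\le4^NU\,(2N^2R)^d\;\#(N^2S'\cap\mathbb Z^n).$$

*Step 3: short integer vectors.* Put $q=2000N^4$ and $\delta=2N^2/q=1/(1000N^2)$. Some residue class modulo $q$ contains at least a $q^{-n}$ fraction of $N^2S'\cap\mathbb Z^n$. Subtract one of these points from each of them and divide by $q$. This yields distinct integer points of $\delta S'$, so
$$\#(\delta S'\cap\mathbb Z^n)\ge\frac1{JR^dU}>(2R+1)^{k-1}.$$
A subspace of dimension $j$ contains at most $(2R+1)^j$ integer points of $[-R,R]^n$, because it projects injectively onto some $j$ coordinates. Hence $\delta S'\cap\mathbb Z^n$ contains linearly independent vectors $p_1,\dots,p_k$.

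*Step 4: parity classes.* The lattice $\Lambda'=\mathbb Z^n\cap\operatorname{span}(p_1,\dots,p_k)$ has rank $k$ and satisfies $\Lambda'\cap2\mathbb Z^n=2\Lambda'$. So it meets exactly $2^k$ parity classes. After reduction modulo the vectors $2p_i$, each of these classes has a representative $\sum c_ip_i$ with $|c_i|\le1$.

Such a representative lies in $\eta S'$, where $\eta=N\delta=1/(1000N)$. Lift it to a vector $w\in\Lambda\cap\eta S$. Then
$$x\pm w\in(1-\eta)x+\eta\overline K\subseteq K,$$
where the inclusion holds because $K$ is a closed box intersected with open halfspaces. Moreover $s_{K,x\pm w}\ge(1-\eta)s$, so $\varphi_{K,x\pm w}\le\varphi^{1-\eta}$. By Lemma 8,
$$U(K,x\pm w)\le(1-\eta)^{-N}U\le U/0.999.\qquad∎$$

**Proof of Theorem 1.** For $1\le k\le n+1$, put
$$\theta_k=\frac1{2JR^d(2R+1)^{k-1}}.$$
Lemma 5(b) gives $u_0\ge\theta_{n+1}$.

Consider a cut made at a time $t$ with $\theta_{k+1}\le u_t<\theta_k$, where $1\le k\le n$. Lemma 9 applies to $(K_t,x_t)$. For each vector $w$ that it provides, at least one of $x_t+w$ and $x_t-w$ is $t$-good, since $1.001/0.999<1.003$. These two points have the same parity. So $t$-good points occur in at least $2^k$ classes.

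By Lemma 7, there are at most $2^{n-k}(1+\log_\kappa(2R+1))$ such times. Summing over $k$ gives $O(2^n\log R)$.

All remaining cuts have $\theta_1\le u_t\le(2/r)^d$. By Lemma 7 with $k=0$, their number is at most $2^n\big(1+\log_\kappa(2J(2R/r)^d)\big)$. Therefore
$$T=O\big(2^n(dL+\log R+N\log2N)\big).\tag{7}$$

If $d\ge n$, then (4) is already $O(2^ndL)$. If $d<n$, then $N\log2N=O(n\log2n)$, and the smaller of (4) and (7) gives the theorem. ∎

## 4. The counterexample

Suppose we place a simplex of volume $1$ over each vertex of $\{0,1\}^n$. The mass is $2^n$, and the maximum depth is about $1/e$. We modify this example by replacing some of the fibers with many small fibers just outside the cube. The small fibers replacing one simplex have total mass greater than $1$. They are arranged so that a suitable halfspace meets only a third of them. The gain comes from $1/3<1/e$.

**Proof of Theorem 3.** First let $n=2^{20}$ and $d=10^8$, and put $p=d-2$.

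*Integer coordinates.* Let $\mathcal C\subseteq\{0,1\}^n$ be the extended Hamming code. It has $2^{n-21}$ words and minimum distance $4$. For $c\in\mathcal C$ and $1\le i\le n$, let
$$c^i=c+(2c_i-1)e_i .$$
So $c^i$ is obtained by pushing coordinate $i$ outward, to $-1$ or $2$. Partition $\{1,\dots,n\}$ into sets $I_1,I_2,I_3$, each of size at most $350{,}000$.

For $a\in\{0,1\}^n$, define the affine function
$$\sigma_a(z)=\sum_i(1-2a_i)(z_i-a_i).$$
On $\{0,1\}^n$ it equals the Hamming distance from $a$. For distinct codewords $c$ and $b$,
$$\sigma_c(c^i)=-1,\qquad\sigma_c(b)\ge4,\qquad\sigma_c(b^i)\ge3.\tag{8}$$

*Continuous coordinates.* Identify $\mathbb R^d$ with $\Pi\times\mathbb R^p$, where $\Pi=\{\xi\in\mathbb R^3:\xi_1+\xi_2+\xi_3=0\}$. In $\Pi$, consider the triangles
$$B=\{\xi:\xi_l\le1\text{ for all }l\},\qquad B_j=\{\xi:\xi_j\le3,\ \xi_l\le-1\text{ for }l\ne j\}\quad(j=1,2,3).$$
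Normalize area so that $|B|=1$. Each $B_j$ is a translate of $\frac13B$, so it has area $\frac19$. All four triangles lie in $-2B=\{\xi:\xi_l\ge-2\text{ for all }l\}$, which has area $4$.

Let $\Delta\subseteq\mathbb R^p$ be a simplex of volume $1$ with centroid $0$. Define $\lambda\in(0,1)$ by $\lambda^p=9\cdot10^{-6}$.

*The body.* Let $C$ be the convex hull of the following sets:

- the *large fibers* $\{a\}\times B\times\Delta$ for $a\in\{0,1\}^n\setminus\mathcal C$, each of volume $1$;
- the *small fibers* $\{c^i\}\times B_j\times\lambda\Delta$ for $c\in\mathcal C$, $j\in\{1,2,3\}$ and $i\in I_j$, each of volume $10^{-6}$.

Then $C$ is a full-dimensional polytope, and
$$\mu(C)\ge2^n+2^{n-21}\big(2^{20}\cdot10^{-6}-1\big)\ge2^n(1+2\cdot10^{-8}).\tag{9}$$

*The integer fibers of $C$.* Let $Z\subseteq[-1,2]^n$ be the projection of $C$ onto $\mathbb R^n$.

The faces $Z\cap\{z_i=-1\}$ and $Z\cap\{z_i=2\}$ are convex hulls of points $c^i$, whose other coordinates are all $0$ or $1$. Hence the integer points of $Z$ outside $\{0,1\}^n$ are exactly the $c^i$, and each is a vertex of $Z$.

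Each $a\in\{0,1\}^n\setminus\mathcal C$ is also a vertex of $Z$. To see this, note that $\sigma_a(a)=0$. If no codeword is adjacent to $a$, then $\sigma_a\ge1$ at all other integer points of $Z$.

Otherwise there is a unique adjacent codeword $c$, which differs from $a$ in a coordinate $l$. Then $\sigma_a\ge1$ at all other integer points of $Z$, except at the points $c^i$ with $i\ne l$, where $\sigma_a=0$. Add to $\sigma_a$ the function $\frac12(1-2a_l)(z_l-a_l)$. It vanishes at $a$, equals $\frac12$ at the exceptional points, and is at least $-\frac12$ on $Z$. So the sum exposes $a$.

It follows that the fibers of $C$ over these vertices are exactly the prescribed large and small fibers. The only other integer fibers lie over the codewords.

Fix $c\in\mathcal C$. The function $\sigma_c$ equals $-1$ on the small fibers attached to $c$, and it is at least $1$ on all other generating sets. So a convex combination lying over $c$ puts weight at most $\frac12$ on large fibers. The fiber over $c$ is therefore contained in $(-2B)\times\frac{1+\lambda}2\Delta$. Using $\cosh t\le e^{t^2/2}$, its volume is at most
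$$4\Big(\frac{1+\lambda}2\Big)^p=4\lambda^{p/2}\cosh^p\Big(\frac{\ln\lambda}2\Big)\le0.012\,\exp\Big(\frac{\ln^2(9\cdot10^{-6})}{8p}\Big)<0.013.\tag{10}$$

*Depth.* Put $\gamma=(p/(p+1))^p>1/e$. We show that every point $(z,\xi,y)\in C\cap\Lambda$ has depth at most $\gamma$. Primed letters denote the variables of a halfspace.

**Case 1: $z$ is not a codeword.** Then $z$ is a vertex of $Z$. Choose an affine function $\ell$ that vanishes at $z$ and is positive on $Z\setminus\{z\}$.

If the fiber over $z$ is small, the halfspace $\{\ell(z')\le0\}$ has mass $10^{-6}$.

If it is large, choose a barycentric coordinate $\beta$ of $\Delta$ with $\beta(y)\ge1/(p+1)$. For large $t$, the halfspace
$$\{\beta(y')-t\,\ell(z')\ge1/(p+1)\}$$
contains the point and misses every other integer fiber. Its mass is $\gamma$.

**Case 2: $z=c$ is a codeword.** Choose $j$ with $\xi_j\ge0$. The halfspace $H=\{\xi'_j\ge\sigma_c(z')\}$ contains the point. By (8), it meets each of the following fibers in a null set:

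- the large fibers, where $\xi_j'\le1\le\sigma_c$;
- the fibers over $b$ and $b^i$ for codewords $b\ne c$, where $\xi_j'\le3\le\sigma_c$;
- the fibers over $c^i$ with $i\notin I_j$, where $\xi_j'\le-1=\sigma_c$.

Only the fiber over $c$ and the fibers over $c^i$ with $i\in I_j$ remain. By (10),
$$\mu(C\cap H)\le0.013+0.35<1/e<\gamma .$$

*Conclusion.* Since $p\ln(1+1/p)\ge1-1/(2p)$, we have $\gamma\le e^{-1}(1+6\cdot10^{-9})$. Together with (9), this proves the theorem for $n=2^{20}$ and $d=10^8$.

For larger dimensions, take products with $[0,1]$. A new continuous coordinate preserves the mass and does not increase any depth. A new integer coordinate doubles the mass. It does not increase any depth either, because a halfspace in one layer can be tilted to miss the other layer. ∎

## 5. A depth bound independent of $d$

We use two classical facts.

- **Grünbaum's inequality [10].** A closed halfspace containing the centroid of a convex body contains at least a $1/e$ fraction of its volume.
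- **The Brunn–Minkowski inequality.** The fiber volumes $w(z)$ of a bounded convex set satisfy $w(\frac{a+b}2)\ge\sqrt{w(a)w(b)}$.

**Proof of Theorem 4.** Let $w(z)$ be the volume of the fiber of $C$ over $z\in\mathbb Z^n$. Scale the continuous coordinates so that $\sum_zw(z)=1$. Let $D$ be any number exceeding the supremum of the depths of points of $C\cap\Lambda$. Put
$$m_{ab}=\min\{w(a),w(b)\},\qquad\Sigma=\sum_{a\equiv b\ (\mathrm{mod}\ 2)}m_{ab}^2 ,$$
where the sum is over ordered pairs, including $a=b$. We bound $\Sigma$ from both sides.

*Lower bound.* In each parity class of positive mass, choose a point $a^*$ of maximum weight. Call a point $b$ of that class *light* if $w(b)\le4^{-(n+1)}w(a^*)$.

For light $b$, Brunn–Minkowski gives $w(\frac{a^*+b}2)\ge2^{n+1}w(b)$. These midpoints are distinct integer points, so the light points of one class have total weight at most $2^{-n-1}$. Hence all light points together have weight at most $\frac12$.

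Split the remaining points of positive weight into at most $(2n+2)2^n$ groups, so that within a group the parities agree and the weights differ by a factor of at most $2$. Within a group, $m_{ab}^2\ge\frac12w(a)w(b)$. By Cauchy–Schwarz,
$$\Sigma\ge\frac12\cdot\frac{(1/2)^2}{(2n+2)2^n}=\frac1{16(n+1)2^n}.\tag{11}$$

*Upper bound.* Fix $z\in\mathbb Z^n$ with $w(z)>0$, and an integer $t\ge2$. Starting from $C$, repeat the following step $2t$ times, stopping early if the fiber over $z$ becomes null. Take the centroid of what remains of that fiber, and delete a closed halfspace $H$ containing it with $\mu(C\cap H)\le D$.

The remaining set is convex, and the deleted mass is at most $2tD$. Since $(1-1/e)^2<\frac12$, Grünbaum's inequality shows that the remaining fiber over $z$ has volume at most $2^{-t}w(z)$.

Consider the ordered pairs $(a,b)$ with
$$a+b=2z\qquad\text{and}\qquad2^{1-t}w(z)<m_{ab}\le2^{2-t}w(z).$$
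For each such pair, Brunn–Minkowski shows that one of the remaining fibers over $a$ and $b$ has volume at most $2^{-t}w(z)$. That fiber has lost at least $m_{ab}/2$.

Each fiber belongs to at most two of these ordered pairs. Summing over them gives $\sum m_{ab}\le8tD$, and therefore
$$\sum m_{ab}^2\le8t\,2^{2-t}D\,w(z).$$

Every pair with $a+b=2z$ and $m_{ab}>0$ satisfies $m_{ab}\le w(z)$, so it is counted for some $t\ge2$. We have $\sum_{t\ge2}t\,2^{2-t}=6$. Summing over $t$ and then over $z$ yields $\Sigma\le48D$. Together with (11), this gives $D\ge1/(768(n+1)2^n)$. ∎

## 6. What remains open

Theorem 1 bounds the number of queries, as do the results it improves. We make no claim about the running time needed to minimize $U$.

We do not know whether the additive term $2^nn\log\min\{2n,R\}$ can be removed. It matters only when $d$ is small compared with $n$ and $dL+\log R<n\log n$.

We also do not know whether $F(n,d)\ge c\,2^{-n}$ for a universal constant $c>0$. By Theorem 3, any such constant is smaller than $1/e$.
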